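\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vl}{v_{\mathrm{lin}}}
\newcommand{\ul}{u_{\mathrm{lin}}}
\newcommand{\jt}{\langle t\rangle}

\title[The Glassey conjecture in high dimensions]{Failure of the Glassey conjecture in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

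\begin{document}

\begin{abstract}
The Glassey conjecture predicts that $\pa_t^2u-\Delta u=|\pa_tu|^p$ has global solutions for small, smooth, compactly supported data in $\R^n$ whenever $p>1+2/(n-1)$. We disprove it in every dimension $n\ge5$: for an interval of powers above $1+2/(n-1)$, arbitrarily small data blow up in finite time. In particular, the Dini criterion for critical derivative nonlinearities does not extend to these dimensions. We also show that small solutions fail to decay like free waves for all $1+2/(n-1)<p<(1+\sqrt5)/2$. The proof constructs a solution whose time derivative has a degenerate zero on a null hyperplane, and follows the beam which the nonlinearity emits there.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, $p>1$ and $f,g\in C_c^\infty(\R^n)$. We study the Cauchy problem
\begin{equation}\label{nlw}
\Box u:=\pa_t^2u-\Delta u=|\pa_tu|^p,\qquad u(0,x)=\vep f,\quad \pa_tu(0,x)=\vep g .
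\end{equation}
A free wave decays like $t^{-(n-1)/2}$, so the potential $|\pa_tu|^{p-1}$ which it produces is integrable in time exactly when
$$p>p_G:=1+\frac2{n-1}.$$
Glassey \cite{Gl} conjectured that $p_G$ is the critical power. In particular, for $p>p_G$ and any $(f,g)$, the problem \eqref{nlw} should have a global solution for all small $\vep$. This is the counterpart, for derivative nonlinearities, of the Strauss conjecture, which grew out of John's work \cite{J79} on $\Box u=|u|^p$. In this paper we show that it is false for every $n\ge5$.

\subsection{Earlier results}

\subsubsection{The Glassey conjecture}
John \cite{J81} proved blow up for $n=3$, $p=2$, and Zhou \cite{Zh} proved it for all $n$ and $1<p\le p_G$. For $p>p_G$, global existence is due to Sideris \cite{Si} for radial data in $\R^3$, and to Hidano--Tsutaya \cite{HT} and Tzvetkov \cite{Tz} for general data when $n=2,3$. For $n\ge4$, Hidano--Wang--Yokoyama \cite{HWY} proved it for radial data and $p_G<p<1+2/(n-2)$. See \cite{DLW} for a recent account. Without symmetry, the vector field method in high dimensions needs more derivatives than the nonlinearity has. We shall see that this reflects a real phenomenon.

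\subsubsection{Dini type criteria}
Wang and Zhang \cite{WZ} determined the threshold in John's problem beyond the scale of powers. Under mild assumptions on $\mu$, the equation $\Box u=|u|^{1+\sqrt2}\mu(|u|)$ in $\R^3$ has small global solutions if and only if $\int_0^1\mu^{1+\sqrt2}(\la)\,d\la/\la<\infty$. They conjectured that a criterion of this kind holds in all dimensions. Part of their evidence is the generalized Glassey problem
\begin{equation}\label{gen}
\Box u=|\pa_tu|^{p_G}\mu(|\pa_tu|).
\end{equation}
By Chen--Palmieri \cite{CP} and Shao \cite{Sh}, the threshold for \eqref{gen} when $n=2,3$ is the Dini condition $\int_0^1\mu(\la)\,d\la/\la<\infty$.

\subsection{The obstruction}
We first explain the mechanism heuristically. Put $m=(n-1)/2$ and $\xi=x_1-t$. Suppose that $\pa_tu\approx\vep\xi$ near a piece of the null hyperplane $\xi=0$. The source $\vep^p|\xi|^p$ is then singular along that hyperplane. Its part at scale $\xi\sim U$ emits a beam of amplitude $\vep^pU^p$, which does not spread before time $1/U$. The nonlinear effect accumulated by then is
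$$U^{-1}(\vep^pU^p)^{p-1}.$$
However small $\vep$ is, this is unbounded as $U\to0$ if $p(p-1)<1$, that is, if
$$p<\phi:=\frac{1+\sqrt5}2 .$$
Now $p_G<\phi$ exactly when $n\ge5$. After time $1/U$ the beam is a spherical wave. Along its rays the nonlinear effect is multiplied by $(m(p-1)-1)^{-1}$, which is large for $p$ near $p_G$. The beam turns out to be positive, so it should blow up as the equation $\Psi'=t^{-m(p-1)}\Psi^p$ does.

\subsection{Our results}
By a \emph{solution} on $[0,T]$ we mean a distributional solution $u\in C([0,T];H^1_{loc})\cap C^1([0,T];L^2_{loc})$ such that
$$\int_0^T\|\pa_tu(t)\|_{L^\infty(B)}^{p-1}\,dt<\infty\quad\text{for every ball }B .$$
This class contains the classical solutions. In it, the energy inequality and Gronwall's lemma give uniqueness in backward light cones. We call a set \emph{past-closed} if it contains the backward light cone of each of its points, down to the initial time.

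\begin{thm}[Blow up above the Glassey exponent]\label{main}
Let $n\ge5$. There is $p_*>p_G$ with the following property. For every $p\in(p_G,p_*)$ there are $f,g\in C_c^\infty(\R^n)$ and $\vep_k\to0$ such that \eqref{nlw} with $\vep=\vep_k$ has no global solution.

More precisely, for each $k$ the problem has a $C^2$ solution on a past-closed set $D_k$, and there is $T_k<\infty$ such that no $u\in L^1_{loc}((0,T_k)\times\R^n)$ with $\pa_tu\in L^p_{loc}$ solves the equation in distributions and agrees with that solution on $D_k\cap\{t<T_k\}$.
\end{thm}

\begin{thm}[Failure of linear decay]\label{decay}
Let $n\ge5$ and $p_G<p<\phi$. There are $c>0$, $f,g\in C_c^\infty(\R^n)$ and $\vep_k\to0$ such that any global solution of \eqref{nlw} with $\vep=\vep_k$ satisfies
$$\sup_{t>0}\,t\,\|\pa_tu(t)\|_{L^\infty}^{p-1}\ge c .$$
\end{thm}

If $\pa_tu$ decayed like a free wave, this supremum would be $O(\vep_k^{p-1})$.

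\begin{remark}
The second part of Theorem \ref{main} shows that the blow up is not just a loss of regularity. The classical solution has no continuation even as a distribution.
\end{remark}

\begin{remark}
Take $\mu(\la)=\la^{p-p_G}$, which is increasing, concave and satisfies the Dini condition. Theorem \ref{main} then shows that this condition is not sufficient for small data global existence in \eqref{gen} when $n\ge5$. By \cite{HWY}, such examples cannot be radial.
\end{remark}

\begin{remark}
The proof does not give an explicit $p_*$, and it says nothing about $n=4$, where $p_G=5/3>\phi$.
\end{remark}

The proof takes place in the half-space $\xi>0$, where we keep $\pa_tu$ positive inside the wave front. The nonlinearity is smooth there, so we need no low regularity existence theory. In Section \ref{pre} we build a free wave with one degenerate zero on $\xi=0$. In Section \ref{local} we perturb it to a nonlinear solution with the same kind of zero, written as a sum of beams, one for each scale. Section \ref{prop} propagates the beams and shows that their sum is positive. Section \ref{blow} proves blow up.

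We use several known ideas. The beams are Knapp examples, estimated with Klainerman's vector fields \cite{Kl}. The reduction to an ordinary differential equation along rays goes back to John and H\"ormander, see \cite{Ho}. The final step localizes Zhou's argument \cite{Zh}. Concentration along a null hyperplane underlies Lindblad's counterexample for rough data \cite{Li}. That a power nonlinearity creates singularities at the zeros of a smooth solution was shown for heat and Schr\"odinger equations in \cite{CDW}.

In view of Theorem \ref{decay}, we expect the following, which we have not proved.

\begin{conjecture}
Theorem \ref{main} holds with $p_*=\phi$.
\end{conjecture}

\subsection*{Notation}
\begin{itemize}
\item We write $x=(x_1,y)$, $\xi=x_1-t$, $\be=x_1+t$, $m=(n-1)/2$ and $\jt=2+|t|$. Thus $\Box=-4\pa_\xi\pa_\be-\Delta_y$ and $\pa_t=\pa_\be-\pa_\xi$.
\item $\chi\in C^\infty(\R;[0,1])$ equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$.
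\item Constants in $\les$ and $O(\cdot)$ may depend on the objects fixed in Section \ref{pre} and on a number $\Lambda$ introduced in Section \ref{local}. They are uniform in $p\in(p_G,p_1]$. Constants in $\sim$ are also independent of $\Lambda$.
\end{itemize}

\section{Preliminary}\label{pre}

\subsection{Parameters and a reduction}\label{red}
Fix $n\ge5$ and $p_1\in(p_G,\phi)$. Let $p_G<p\le p_1$ and $\de=m(p-1)-1>0$. Since $p_1<2\le m$ and $p_1(p_1-1)<1$, we can fix an integer $M\ge2$ such that, with $\theta=1/(2M)$, the numbers
\begin{equation}\label{param}
\gamma=m-p-n\theta,\qquad \nu=1-2\theta-(p+\theta)(p-1)
\end{equation}
have positive lower bounds.

Divide $u$ by $\vep$ and move the initial time to $t=-1$. The equation becomes
\begin{equation}\label{eqk}
\Box u=\ka|\pa_tu|^p,\qquad \ka=\vep^{p-1}.
\end{equation}
We work in the past-closed set $H=\{t\ge-1,\ \xi\ge0\}$, and write $\cL F=\pa_tu$, where $\Box u=F$ with zero data at $t=-1$.

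For a sequence $\ka\to0$, we shall construct data for \eqref{eqk} which are bounded in $C^\infty$ and supported in a fixed ball, and for which the conclusions follow from the behavior of the solution in $H$ alone. This suffices, for the following reason.

The equation in \eqref{nlw} and the quantity $t|\pa_tu|^{p-1}$ are invariant under $u\mapsto a^{(2-p)/(p-1)}u(at,ax)$ and under rigid motions. Choose unit vectors $\omega_k$ and radii $r_k>0$ with $r_k+r_l<1-\omega_k\cdot\omega_l$ for $k\ne l$. Rescale and move the example, and then take $\ka$ small. We obtain data $(f_k,g_k)$ for \eqref{nlw}, supported in $B(\omega_k,r_k)$ and of $C^k$ norm at most $4^{-k}$, for which only the data in $\{x\cdot\omega_k\ge1-r_k\}$ matter. This half-space misses the other balls. So we may take $(f,g)=\sum_k2^k(f_k,g_k)$ and $\vep_k=2^{-k}$.

\subsection{A free wave with a degenerate zero}
Call $\zeta$ \emph{admissible} if it is the time derivative of a real free wave with $C_c^\infty$ data. The plane waves
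\begin{equation}\label{plane}
\exp i\Big(\la\be+\omega\cdot y-\frac{|\omega|^2}{4\la}\xi\Big),\qquad \la\ne0,\ \omega\in\R^{n-1},
\end{equation}
have nonzero time frequency, and their jets in $(\be,y)$ at the origin span all jets of order $2M$. Taking real combinations and cutting off the data at $t=0$, we get admissible $\zeta_\alpha$, supported in $|x|\le1+|t|$, with
$$\pa_{\be,y}^{\alpha'}\zeta_\alpha(0)=\de_{\alpha\alpha'},\qquad|\alpha|,|\alpha'|\le2M .$$

Given $L\ge2$, $s_0\in(0,1)$ and $s_1>4$, put
$$s=|x+Le_1|-t-L,\qquad \Sigma=\{t\ge-1,\ s\ge-s_0\},\qquad \varphi=e^{-1/(s_1-s)}\quad(s<s_1).$$
Since $\xi\le s\le|x|-t$, we have $H\subset\Sigma$. Let $Z_0$ denote the translations and the rotations about $-Le_1$.

\begin{lem}\label{free}
For suitable $L,s_0,s_1$ there is a smooth free wave $\ul$ on $\Sigma$, vanishing for $s\ge s_1$, such that $\vl=\pa_t\ul=R_0-\zeta$. Here $\zeta$ is admissible and vanishes for $s\ge s_1-1$, and the following hold.
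\begin{itemize}
\item[(1)] For $s<s_1$, every $\epsilon>0$ and every $a$,
$$R_0\gtrsim_\epsilon\jt^{-m}\varphi^{1+\epsilon},\qquad |Z_0^aR_0|\les_{a,\epsilon}\jt^{-m}\varphi^{1-\epsilon}.$$
\item[(2)] There is $c_0>0$ such that, with $b=c_0^{-1}(\be^2+|y|^2)^M$ and $W=c_0(\xi+b)$, we have near the origin
$$\vl=W+O\big(|\xi|\,|(\xi,\be,y)|+|(\be,y)|^{2M+1}\big).$$
\item[(3)] $\vl\sim R_0$ on $H\cap\{s<s_1\}$, outside any fixed neighborhood of the origin.
\end{itemize}
\end{lem}

\begin{proof}
Choose $q\in C_c^\infty(\R^n)$ with $q=1-(\be^2+|y|^2)^M$ near the origin and $q<1$ elsewhere. Let $\tau>0$ be small. Multiply $\hat q(\la,\omega)$ by an even cutoff with compact support in $\{\la\ne0\}$, extend by \eqref{plane}, and cut off the resulting Schwartz data at a large radius. This gives an admissible $\zeta'$ whose restriction to $\xi=0$ is within $\tau$ of $q$ in $C^{2M+1}(\R^n)$. Put $K_0=3+\|\zeta'\|_{C^1(\R^{1+n})}$ and $s_0=1/(2K_0)$. Choose $s_1>4$ so that $\zeta'=0$ when $t\ge-1$ and $|x|-t\ge s_1-1$.

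The Weyl fractional integral is invertible on smooth functions supported in a left half-line. Hence there is a smooth $f_0$, vanishing on $[s_1,\infty)$ and equal to $\varphi$ just to the left of $s_1$, such that
$$\Psi_0(s)=\int_0^\infty f_0(s+\la)(2\la)^{m-1}d\la$$
equals $1+K_0s$ on $[-s_0,1]$, is at least $1+K_0$ on $[1,s_1-1]$, and is positive on $[s_1-1,s_1)$. With $r=|x+Le_1|$, set
\begin{align*}
R_0&=L^m\int_0^\infty f_0(r\cosh\vartheta-t-L)\sinh^{n-2}\vartheta\,d\vartheta\\
&=\Big(\frac Lr\Big)^m\int_0^\infty f_0(s+\la)\Big(2\la+\frac{\la^2}r\Big)^{m-1}d\la .
\end{align*}
This is a free wave, since $\Box$ of the first integrand is $-r^{-1}\pa_\vartheta(f_0'\sinh^{n-1}\vartheta)$. Replacing $f_0$ by $\int_s^\infty f_0$ gives a free wave with time derivative $R_0$. We have $R_0=(L/r)^m(\Psi_0(s)+O(1/L))$, and $R_0\to\Psi_0(\xi)$ in $C^\infty_{loc}$ as $L\to\infty$. For large $L$, (1) follows, because $f_0=\varphi$ near $s_1$.

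Let $\zeta=\zeta'+\sum c_\alpha\zeta_\alpha$, with $c_\alpha$ chosen so that $(R_0-\zeta)|_{\xi=0}$ and $1-q$ have the same Taylor polynomial of degree $2M$. For large $L$ we have $c_\alpha=O(\tau)$. Thus $|\zeta|\le C\jt^{-m}$ with $C$ independent of $L$, and there is $t_2$ such that $|\zeta|\le R_0/2$ in $H$ for $t\ge t_2$ and all large $L$.

For $t\le t_2+1$ the support of $\zeta$ lies in a fixed ball. On this ball, if $\tau$ is small and $L$ is large, then:
\begin{itemize}
\item $\vl|_{\xi=0}$ is within $O(\tau)$ of $1-q$ in $C^{2M+1}$, and so is positive away from the origin;
\item $\pa_\xi\vl\ge1$ for $0\le\xi\le1$;
\item $\vl\ge1$ for $1\le\xi\le s_1-1$.
\end{itemize}
This proves (3), and (2) with $c_0=\pa_\xi\vl(0)$.
\end{proof}

Put $k=2(n+2)M$ and $q_0=(1+p_G)/2$. For $w$ on $\Sigma$ vanishing for $s\ge s_1$, define
$$\|w\|_{0,t}=\sum_{|a|\le k+n}\|\varphi^{-q_0}Z_0^aw(t)\|_{L^2(\Sigma_t)},\qquad \|w\|_0=\sup_t\|w\|_{0,t}.$$
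Sobolev's inequality on the shell $\Sigma_t$ gives
\begin{equation}\label{sob0}
|Z_0^aw|\les_\epsilon\jt^{-m}\varphi^{q_0-\epsilon}\|w\|_{0,t},\qquad|a|\le k .
\end{equation}
The function $s$ does not increase along future causal curves, and the weight increases with $s$. So the energy inequality holds on $\Sigma$ with this weight:
\begin{equation}\label{en0}
\|\cL F\|_{0,t}\les\|F\|_{0,-1}+\int_{-1}^t\|F\|_{0,t'}dt' .
\end{equation}
The first term on the right accounts for the data of the time derivatives.

\subsection{Beams}
Fix a small $\eta>0$. For $j\ge0$ put $Y_j=\eta^j$ and $U_j=Y_j^{2M}$. For $j\ge1$ put
$$T_j=\frac{Y_j^2}{U_j},\qquad \ell_j=Y_j\Big(1+\frac t{T_j}\Big),\qquad \rho_j=|x+T_je_1|-t-T_j .$$
The $j$-th beam has thickness $U_j$ and width $\ell_j$, and it begins to spread at time $T_j$. Its amplitude will be
\begin{equation}\label{amp}
A_j(t)=\ka U_j^pY_j\Big(1+\frac t{T_j}\Big)^{-m}\sim\ka\min\big(U_j^{p+\theta},\,U_j^{-\gamma}\jt^{-m}\big).
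\end{equation}
Inside $H$ it will be supported in
$$\Omega_j=H\cap\{\rho_j\le U_j,\ t\ge-Y_j\}.$$
The set $H\setminus\Omega_j$ is past-closed, and on $\Omega_j$
\begin{equation}\label{om}
0\le\xi\le U_j,\qquad|y|^2\le3U_j(t+T_j).
\end{equation}
We also use the larger box
$$B_j(t)=\{x:\ x_1+T_j>0,\ |\rho_j|\le4U_j,\ |y|\le4\ell_j\},$$
and $B_j^*(t)$, defined with $40$ in place of $4$.

Let $O=x_1\nabla_y-y\pa_1$, and let $Z_j$ denote the vector fields
$$Y_j\pa_\be,\qquad U_j\pa_1,\qquad Y_j\nabla_y,\qquad (U_j/Y_j)\,O .$$
They commute with $\Box$ and $\pa_t$. Define
$$\|w\|_{j,t}=(U_j\ell_j^{n-1})^{-1/2}\sum_{|a|\le k}\|Z_j^aw(t)\|_{L^2(\R^n)},$$
and let $|w|_{j,t}$ be the same expression with $L^2(B_j(t))$. Since $A_j\ell_j^m$ is constant in time, the energy inequality gives, for $F$ vanishing near $t=-1$,
\begin{equation}\label{en}
\frac{\|\cL F\|_{j,t}}{A_j(t)}\le\int_{-1}^t\frac{\|F\|_{j,t'}}{A_j(t')}\,dt' .
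\end{equation}

\begin{lem}\label{geom}
If $\eta$ is small, the following hold for $j\ge1$.
\begin{itemize}
\item[(1)] $B_j^*\subset\{|s|\le s_0\}$. If $j\ge2$, then $B_j^*\subset B_{j-1}\cap\{\rho_{j-1}\le U_{j-1}/2\}$.
\item[(2)] $\sup_{B_j^*(t)}|Z_j^aw|\les\|w\|_{j,t}$ for $|a|\le k-n$. The norm $|\cdot|_{j,t}$ is an algebra norm up to a constant, and composition with a smooth function is Lipschitz on its bounded sets, uniformly in $j$ and $t$.
\item[(3)] $|w|_{j,t}\les\|w\|_{i,t}$ for $1\le i\le j$. The terms with $|a|\ge2M$, and those containing $U_j\pa_1$, are $\les(U_j/U_i)\|w\|_{i,t}$.
\end{itemize}
The same holds if $Y_j\pa_\be$ is omitted from $Z_j$. In that case $|\cdot|_{j,t}$ is equivalent to the $H^k$ norm in the coordinates $(\rho_j/U_j,\,y/\ell_j)$.
\end{lem}

\begin{proof}
On $B_j^*$ and for $L\le T\le T_j$ we have $0\le-\pa_T(|x+Te_1|-T)\le C|y|^2/(t+T)^2$. Integrating in $T$ gives, with $C$ independent of $\eta$,
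$$0\le\rho_{j-1}-\rho_j\le CU_j\frac{t+T_j}{t+T_{j-1}}\le C\eta^2U_{j-1},\qquad 0\le s-\rho_j\le CY_j^2 .$$
Also $\ell_j\le2\eta\ell_{j-1}$. This proves (1).

Put $\hat\rho=\rho_j/U_j$ and $\hat y=y/\ell_j$. On $B_j^*$, direct differentiation shows that $\hat\rho$, $\hat y$ and all their $Z_j$-derivatives are bounded. Moreover,
$$U_j\pa_1=\frac{x_1+T_j}{|x+T_je_1|}\,\pa_{\hat\rho},\qquad Y_j\nabla_y+\frac{U_j}{Y_j}O=\frac{x_1+T_j}{t+T_j}\,\nabla_{\hat y}.$$
Both coefficients are close to $1$, and $dx\sim U_j\ell_j^{n-1}d\hat\rho\,d\hat y$. So (2) and the last assertion follow from Sobolev's inequality on a fixed cylinder and the Leibniz rule.

Each field of $Z_j$ is a constant at most $\eta^{j-i}$ times the corresponding field of $Z_i$. For $|a|\le k-n$, (3) therefore follows from (1) and (2). For $|a|>k-n$, the change of normalization costs at most $C(U_i/U_j)^{n/2}$, while the fields gain $\eta^{(j-i)|a|}\le(U_j/U_i)^{n/2+1}$.
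\end{proof}

By (1) the sets $\Omega_j$ are nested. For $z\in H$ with $\xi>0$, let $j(z)$ be the largest $j$ with $z\in\Omega_j$, and $j(z)=0$ if there is none.

\section{Formation of the beams}\label{local}

\subsection{A system for the beams}
Let $\Lambda$ be large. Take $\Theta\in C_c^\infty((0,\infty))$ with $0\le\Theta(a)\le a^p$ and $\Theta(a)=a^p$ on $[\Lambda^{-1},\Lambda]$, and put
$$N(R,v)=R^p\,\Theta(v/R),\qquad R>0 .$$
We shall solve an equation with nonlinearity $N(R,\pa_tu)$, where $R$ is the expected size of $\pa_tu$, and show afterwards that $\pa_tu\sim R$. The number $\Lambda$ is fixed larger than the constants in all such comparisons. This is possible because they do not depend on $\Lambda$.

For $j\ge1$ put
\begin{align*}
\chi_j&=\chi(\rho_j/U_j)\,\chi(-t/Y_j),\\
\tilde\chi_j&=\chi(|\rho_j|/4U_j)\,\chi(|y|/4\ell_j)\,\chi(-t/4Y_j)\,1_{x_1+T_j>0},\\
S_j&=\chi(t)\big[t^{2M}+U_j\chi(|t|/Y_j)\big]+(1-\chi(t))\Big[R_0+\sum_{i=1}^jA_i\Big],\\
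R_j&=(1-\chi_j)R_{j-1}+\chi_jS_j .
\end{align*}
The cutoff $\tilde\chi_j$ is smooth, is supported in $B_j$, and equals $1$ on $\Omega_j$. We have $R_j=R_{j-1}$ on $H\setminus\Omega_j$. By Lemma \ref{geom}(1), $R_{j-1}=S_{j-1}$ on the support of $\tilde\chi_j$ when $j\ge2$. Let
$$\sigma_j(t)=U_j+t^{2M}\quad(t\le1),\qquad \sigma_j(t)=t^{-m}+\sum_{i=1}^jA_i(t)\quad(t>1).$$
On $B_j(t)$, for $t\ge-4Y_j$, the definitions give
\begin{equation}\label{ref}
\begin{gathered}
R_j\sim R_{j-1}\sim\sigma_j,\qquad|Z_j^aR_j|+|Z_j^aR_{j-1}|\les\sigma_j,\\
|Z_j^a(R_j-R_{j-1})|\les A_j\quad\text{if }t\ge Y_{j-1}.
\end{gathered}
\end{equation}

The unknowns are $w_0$, defined on $\Sigma$, and $w_j$ for $j\ge1$, defined for all $x\in\R^n$. Put $v_j=\vl+w_0+\dots+w_j$ and
\begin{equation}\label{src}
F_0=N(R_0,v_0),\qquad F_j=\tilde\chi_j\big[N(R_j,v_j)-N(R_{j-1},v_{j-1})\big].
\end{equation}
We require $w_j=0$ on $H\setminus\Omega_j$. Then $F_j$ and $\cL F_j$ vanish there too, and
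\begin{equation}\label{tele}
F_0+\dots+F_j=N(R_j,v_j)\quad\text{on }H .
\end{equation}
We shall use the formula
\begin{equation}\label{diff}
F_j=\tilde\chi_j\int_0^1\nabla N\big(R_{j-1}+a(R_j-R_{j-1}),\,v_{j-1}+aw_j\big)\cdot(R_j-R_{j-1},\,w_j)\,da,
\end{equation}
in which $\nabla N$ is homogeneous of degree $p-1$ and $|\nabla N(R,v)|\les R^{p-1}$.

Write $F_0=R_0^p\,\Theta(1-\zeta/R_0+w_0/R_0)$. Since $1<q_0<p_G$, Lemma \ref{free}(1), \eqref{sob0} and the Leibniz rule give, on the ball $\|w_0\|_0\le1$,
\begin{equation}\label{F0}
\|F_0\|_{0,t}\les\jt^{-1-\de},\qquad\|F_0-F_0'\|_{0,t}\les\jt^{-1-\de}\|w_0-w_0'\|_0 .
\end{equation}
Indeed, division by $R_0$ is absorbed by $q_0>1$, the weight $\varphi^{-q_0}$ is absorbed by $R_0^p$, and $|\Sigma_t\cap\{s<s_1\}|^{1/2}\jt^{-mp}\sim\jt^{-1-\de}$.

\subsection{The solution for $t\le1$}
We preserve the degenerate zero by adjusting finitely many parameters in the data. Let $X$ be the Banach space of sequences $w=(w_j)_{j\ge0}$ on $-1\le t\le1$, with the supports described above, such that
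$$\|w\|_X=\ka^{-1}\|w_0\|_0+\sup_{j\ge1,\,t}\frac{\|w_j\|_{j,t}}{A_j(t)}<\infty$$
and
\begin{equation}\label{jets}
\sum_{j\ge0}\pa_{\be,y}^\alpha w_j(0)=0,\qquad|\alpha|<2M .
\end{equation}
The terms in \eqref{jets} are $O(\ka U_j^{p-1}\|w\|_X)$, so the series converges.

\begin{lem}\label{taylor}
For $w\in X$, $j\ge1$ and $|t|\le1$,
$$|w_0+\dots+w_j|_{j,t}\les\ka\|w\|_X\,\sigma_j(t),\qquad|\vl|_{j,t}\les\sigma_j(t).$$
If $|t|\le Y_{j-1}$, then also $|\vl-W|_{j,t}\les Y_jU_j$.
\end{lem}

\begin{proof}
For $|t|\le1$, the box $B_j(t)$ lies in $\{|\xi|\les U_j,\ |(\be,y)|\les d\}$, where $d=Y_j+|t|$. There $|\cdot|_{j,t}$ is equivalent to the norm formed with $U_j\pa_\xi$ and $Y_j\pa_{\be,y}$ alone. The bounds for $\vl$ follow from Lemma \ref{free}(2) and Taylor's formula.

Let $\|w\|_X=1$, and let $P_i(\be,y)$ be the Taylor polynomial of $w_i|_{\xi=0}$ of degree $2M-1$. Sobolev's inequality bounds the derivatives of $w_i$ of order at most $2M$ in $U_i\pa_\xi$ and $Y_i\pa_{\be,y}$ by $C\ka U_i^p$. If $i\le j$ and $Y_i\ge d$, Taylor's formula and Lemma \ref{geom}(3) (or \eqref{sob0} when $i=0$) give
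$$|w_i-P_i|_{j,t}\les\ka U_i^p(d/Y_i)^{2M}=\ka U_i^{p-1}d^{2M}.$$
If $Y_i<d$, the same bound holds for $|P_i|_{j,t}$, and for $|w_i|_{j,t}$ when $i\le j$. By \eqref{jets},
$$w_0+\dots+w_j=\sum_{i\le j}(w_i-P_i)-\sum_{i>j}P_i .$$
Summing over $i$ and using $d^{2M}\sim\sigma_j$ completes the proof.
\end{proof}

For $j\ge2$, define model sources by
$$F_j^0=\tilde\chi_j\big[N(R_j,W)-N(R_{j-1},W)\big]1_{t\le1/2}.$$
They are smooth, and vanish for $t\ge Y_{j-1}$ and on $H\setminus\Omega_j$.

\begin{prop}\label{loc}
For small $\ka$ there are $w\in X$ with $\|w\|_X\les1$ and numbers $c_\alpha=O(\ka)$ such that
\begin{equation}\label{sys}
w_0=\ka\cL F_0+\sum_{|\alpha|<2M}c_\alpha\zeta_\alpha,\qquad w_j=\ka\cL F_j\quad(j\ge1).
\end{equation}
Moreover,
\begin{equation}\label{model}
\ka\int_{-1}^1\frac{\|F_j-F_j^0\|_{j,t}}{A_j(t)}\,dt\les Y_j+\ka,\qquad j\ge2 .
\end{equation}
\end{prop}

\begin{proof}
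Map $w$ to the right side of \eqref{sys}, with $c_\alpha=-\ka\sum_j\pa^\alpha_{\be,y}\cL F_j(0)$. The image satisfies \eqref{jets} and the support conditions. Let $\|w\|_X\le C_0$ and $\ka C_0\le1$. By Lemma \ref{taylor}, $v_j/\sigma_j$ and $v_{j-1}/\sigma_j$ are bounded in $|\cdot|_{j,t}$. Now $F_j=0$ for $t\le-4Y_j$, and \eqref{ref}, \eqref{diff} and Lemma \ref{geom}(2) give
$$\|F_j\|_{j,t}\les U_j^p\quad(t\le Y_{j-1}),\qquad\|F_j\|_{j,t}\les(1+C_0)A_j\quad(Y_{j-1}\le t\le1).$$
Since $\ka U_j^pY_{j-1}\sim A_j$, it follows from \eqref{en0}, \eqref{en} and \eqref{F0} that the image has norm $\les1+\ka(1+C_0)$. So the ball is preserved if $C_0$ is large and $\ka$ is small.

For two elements of the ball at distance $d$, the same tools give
$$\|F_j-F_j'\|_{j,t}\les\ka d\,U_j^p\quad(t\le Y_{j-1}),\qquad\|F_j-F_j'\|_{j,t}\les d\,A_j\quad(Y_{j-1}\le t\le1),$$
and $\|F_0-F_0'\|_{0,t}\les\ka d$. Hence the map has Lipschitz constant $O(\ka)$ and has a fixed point.

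Finally, for $t\le Y_{j-1}$, Lemma \ref{taylor} shows that $v_j$ and $v_{j-1}$ differ from $W$ by $O((Y_j+\ka)U_j)$ in $|\cdot|_{j,t}$. This gives \eqref{model}.
\end{proof}

As initial data we take those of $\ul$, corrected by the free waves whose time derivatives are $c_\alpha\zeta_\alpha$, and extended smoothly from $\Sigma$ to $\R^n$. They are bounded in $C^\infty$ and supported in a fixed ball.

Let $z\in H$, with $t\le1$, $\xi>0$ and $j=j(z)\ge1$. Since $z\in\Omega_j\setminus\Omega_{j+1}$, Lemma \ref{free} and \eqref{om} give
$$\vl\sim W\sim\xi+t^{2M}+|y|^{2M}\sim\sigma_j\sim R_j .$$
With Lemma \ref{taylor}, and with \eqref{sob0} when $j(z)=0$, we obtain for small $\ka$
\begin{equation}\label{comp1}
v_{j(z)}\sim R_{j(z)}\qquad\text{on }H\cap\{t\le1,\ \xi>0,\ s<s_1\}.
\end{equation}

By \eqref{en0}, \eqref{F0} and another contraction, with the $c_\alpha$ now fixed, $w_0$ extends to all $t\ge-1$ when $\ka/\de$ is small, and
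\begin{equation}\label{w0}
\|w_0\|_0\les\ka/\de .
\end{equation}

\section{Propagation: proof of Theorem \ref{decay}}\label{prop}

\subsection{The profile}
For $t\ge1$ and $\xi>0$, put
$$V=\int_{|(\be',y')|\le1}(\be-\be')^{-m}\,\Xi^{p-m}\,d\be'dy',\qquad \Xi=\xi+\frac{|y-y'|^2}{\be-\be'}+b(\be',y').$$
The next lemma shows that the model beams add up to a positive function, comparable to the sum of their amplitudes.

\begin{lem}\label{profile}
There are $c_1,c_2\sim1$ such that the following hold at points $z$ with $t\ge1$ and $0<\xi\le1$.
\begin{itemize}
\item[(1)] $t^{-m}+\ka V\sim t^{-m}+\sum_{j=1}^{j(z)}A_j(t)$.
\item[(2)] For every $\tau>0$, \ $\big|\sum_{j\ge2}\cL F_j^0-c_1V\big|\le\tau V+C_\tau t^{-m}$.
\item[(3)] If $\rho=|x|-t\le1$ and $t\gtrsim K\rho^{2\theta-1}$ with $K$ large, then
$$c_1|x|^mV=\big(1+O(K^{-1/2})\big)c_2\rho^{-\gamma}+O(1).$$
\end{itemize}
\end{lem}

\begin{proof}
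(1) We have $\be-\be'\sim t$ and $\Xi^{p-m}\les1+\sum_{j\ge2}U_j^{p-m}1_{\Xi\le U_j}$. The inequality $\Xi\le U_j$ forces $\xi\le U_j$, $|(\be',y')|\les Y_j$ and $|y-y'|^2\les U_jt$, with constants independent of $\eta$. As in Lemma \ref{geom}(1), this implies $z\in\Omega_{j-1}$ if $\eta$ was chosen small. The set of such $(\be',y')$ has measure $\les Y_j\min(Y_j^2,U_jt)^m$, and
$$\ka t^{-m}U_j^{p-m}Y_j\min(Y_j^2,U_jt)^m\sim A_j(t).$$
This gives the upper bound, since $A_{j+1}\sim A_j$ and $A_1\sim\ka t^{-m}$.

Conversely, let $z\in\Omega_j$. By \eqref{om}, the set where $|\be'|\le Y_j$, $|y'|\le2Y_j$ and $|y-y'|\le2\sqrt{U_jt}$ has measure $\gtrsim Y_j\min(Y_j^2,U_jt)^m$, and $\Xi\les U_j$ on it. Hence $\ka V\gtrsim A_j$. By \eqref{amp}, a sum $\sum_{i\le j}A_i$ is comparable to its largest term. None of these constants involves $\Lambda$.

(2) The sum $\sum_{j\ge2}F_j^0$ telescopes on $H$. It has bounded support and is smooth away from the origin. Near the origin it equals $W^p-N(R_1,W)$, because $W\sim R_{j(z)}$ there. Put $E_l(a)=\int_1^\infty\la^{l-p-1}e^{-\la a}d\la$. As $1<p<2$, we have $\Gamma(-p)>0$ and
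$$a^p=\frac1{\Gamma(-p)}\int_0^\infty(e^{-\la a}-1+\la a)\la^{-p-1}d\la=\frac{E_0(a)}{\Gamma(-p)}+(\text{an entire function}).$$
Let $\chi_*=\chi(|(\be,y)|)$. Then $\sum_jF_j^0$ differs on $H$ from $c_0^p\Gamma(-p)^{-1}\chi_*E_0(\xi+b)$ by a smooth function with bounded support.

On functions of the form $e^{-\la\xi}u_\la(\be,y)$, the operator $\Box$ acts as the heat operator $4\la\pa_\be-\Delta_y$. Duhamel's formula for the heat equation therefore shows that
$$\mathcal U=\frac1{4\pi^m}\int_{\be'<\be}\chi_*(\be',y')\,(\be-\be')^{-m}E_{m-1}(\Xi)\,d\be'dy'$$
solves $\Box\,\mathcal U=\chi_*E_0(\xi+b)$ in $\xi>0$. At $t=-1$ it vanishes for $\xi\le1$ and is rapidly decreasing with all derivatives. By the dispersive estimate for smooth data and sources,
$$\sum_{j\ge2}\cL F_j^0=\frac{c_0^p}{\Gamma(-p)}\,\pa_t\mathcal U+O(t^{-m}).$$
For $t\ge1$, differentiation gives
$$\pa_t\mathcal U=\frac1{4\pi^m}\int\chi_*\,(\be-\be')^{-m}\Big[E_m(\Xi)+O\big(\Xi E_m(\Xi)+E_{m-1}(\Xi)\big)\Big]d\be'dy' .$$
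Here $E_m(a)=\Gamma(m-p)a^{p-m}+O(1)$. The function $aE_m(a)+E_{m-1}(a)$ is $o(a^{p-m})$ as $a\to0$, and is bounded for $a$ away from $0$. This proves (2) with $c_1=c_0^p\Gamma(m-p)/(4\pi^m\Gamma(-p))>0$.

(3) The identity $|x|^2-t^2=\xi\be+|y|^2$ gives $\xi+|y|^2/\be=\rho(1+O(1/t))$. Also
$$|y'|^2/t\les(\rho+b)^{2\theta}\rho^{1-2\theta}/K\le(\rho+b)/K .$$
Hence $\Xi=(\rho+b)(1+O(K^{-1/2}))$ and $\be-\be'=2|x|(1+O(1/K))$. Since $\gamma>0$, the integral of $(\rho+b)^{p-m}$ over $\R^n$ converges and equals a constant times $\rho^{-\gamma}$. Its part over $|(\be',y')|>1$ is $O(1)$.
\end{proof}

\subsection{Continuation of the beams}
Fix a large integer $J$ and a number $K\ge1$. Put
$$h=U_J,\qquad t_*=KT_J,\qquad H'=H\cap\{\xi>h/2\},\qquad g_J=\ka^pU_J^{-\nu}.$$
The sets $\Omega_j$ with $j>J$ do not meet $H'$, so we continue only the beams $1\le j\le J$ beyond $t=1$. Write $w_j=\pa_tu_j$, where $\Box u_j=\ka F_j$ with zero data. This is a triangular semilinear system with smooth nonlinearities. Its solution persists while its $H^k$ norm is finite, and it keeps the support conditions.

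Put $v=v_J$ and $R=R_J$. By \eqref{tele}, $v=\pa_t\bar u$ for a function $\bar u$ which has our initial data and satisfies
\begin{equation}\label{ubar}
\Box\bar u=\ka N(R,v)\quad\text{in }H' .
\end{equation}

From now on we omit $Y_j\pa_\be$ from $Z_j$. Put
$$\cN(t)=\max_{1\le j\le J}\frac{\|\pa u_j\|_{j,t}}{A_j(t)},\qquad \cM(t)=\max_{1\le j\le J}\,\sup_{B_j(t)}\frac{|w_j|}{A_j(t)},\qquad \cG(t)=\ka\int_1^t\sigma_J^{p-1}dt' .$$
Then $\cM\les\cN$, and $\cN(1)\les1$ by the proof of Proposition \ref{loc}. Lemma \ref{geom} and \eqref{w0} give $|v_j|_{j,t}\les\sigma_j(1+\cN)$ and $\sup_{B_j}|v_j|\les\sigma_j(1+\cM)$. We apply Moser's product and composition inequalities to \eqref{diff}, in the coordinates of Lemma \ref{geom}. This yields
\begin{equation}\label{moser}
|F_j|\les\sigma_J^{p-1}A_j(1+\cM),\qquad\|F_j\|_{j,t}\le C(\cM)\,\sigma_J^{p-1}A_j(1+\cN),
\end{equation}
where $C(\cdot)$ is an increasing function. The energy inequality then gives
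\begin{equation}\label{gron}
\cN(t)\le C+\int_1^tC(\cM)(1+\cN)\,d\cG .
\end{equation}

By \eqref{amp}, $\sum_{j\le J}A_j\les\ka t^{-(p+\theta)/(1-2\theta)}$ for $t\le T_J$, and $\sum_{j\le J}A_j\les\ka U_J^{-\gamma}t^{-m}$ for $t\ge T_J$. Since $\nu>0$, integration gives
\begin{equation}\label{gain}
\cG(t_*)\les\frac\ka\de+g_J\log(2K),\qquad\cG(\infty)\les\frac{\ka+g_J}\de .
\end{equation}

\begin{prop}\label{weak}
Let $\tau>0$ be small. If $g_J\log(2K)$ and $\ka/\de$ are small enough in terms of $\tau$, then the beams exist up to time $t_*$, with $\cN\les1$, and
\begin{equation}\label{close}
\Big|\sum_{j=1}^Jw_j-c_1\ka V\Big|\le\tau(t^{-m}+\ka V)\quad\text{on }H'\cap\{1\le t\le t_*,\ \xi\le1\}.
\end{equation}
Moreover $v\sim R$ on $H'\cap\{t\le t_*,\ s<s_1\}$, and $\bar u$ solves \eqref{eqk} on $H'\cap\{t\le t_*\}$.
\end{prop}

\begin{proof}
The bound on $\cN$ follows from \eqref{gron} and \eqref{gain} by continuity. By \eqref{en}, \eqref{model} and \eqref{moser},
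$$|w_j-\ka\cL F_j^0|\les(Y_j+\ka+\cG(t_*))A_j1_{\Omega_j}\quad\text{on }H,\qquad2\le j\le J .$$
We also have $|w_1|\les\ka t^{-m}$. For any $j_0$,
$$\sum_{j\le j(z)}Y_jA_j\le C_{j_0}\ka t^{-m}+Y_{j_0}\sum_{j\le j(z)}A_j .$$
Take $j_0$ large and then $\ka$ small. Parts (1) and (2) of Lemma \ref{profile} give \eqref{close}.

On $\Omega_1\cap\{t\ge1\}$ we have $\vl\sim t^{-m}$ and $R\sim t^{-m}+\ka V$. So $v\sim R$ there, by \eqref{close} and \eqref{w0}. On $H'\setminus\Omega_1$ we have $v=v_0\sim R_0=R$. For $t\le1$ we use \eqref{comp1}. Hence $N(R,v)=|v|^p$ throughout. Both sides vanish for $s\ge s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Take $p_1=p$ and $K=1$. For each large $J$, choose $\ka$ so that $g_J$ equals a small fixed constant. Then $\ka\to0$ as $J\to\infty$. By uniqueness, a global solution of \eqref{eqk} equals $\bar u$ on $H'\cap\{t\le T_J\}$. The point $t=T_J$, $\xi=h$, $y=0$ lies in $\Omega_J$. There $v\sim R\gtrsim A_J$, and so
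$$\ka T_Jv^{p-1}\gtrsim\ka T_J(\ka U_J^pY_J)^{p-1}=g_J .$$
The left side is $t|\pa_tu|^{p-1}$ for the original equation, up to the shift of time. We conclude by Section \ref{red}.
\end{proof}

\section{Blow up: proof of Theorem \ref{main}}\label{blow}

\subsection{Choice of parameters}
With $c_2$ as in Lemma \ref{profile}, let $P(\rho)=c_2\ka\rho^{-\gamma}$. Its weighted mean over $[h,2h]$ is
$$\bar P=\frac m{h^m}\int_h^{2h}P(\rho)(\rho-h)^{m-1}d\rho=\la P(2h),$$
where $\la$ depends only on $m$ and $\gamma$, and $\la-1\sim1$. Define $\Psi_*$ by
$$\Psi_*^{1-p}=\frac{(p-1)\ka}{2\de}\,t_*^{-\de}.$$
The solution of $\Psi'=\frac\ka2t^{-1-\de}\Psi^p$ with $\Psi(t_*)=B>0$ blows up in finite time if $B>\Psi_*$. If $B<\Psi_*$, it is bounded by
\begin{equation}\label{odeb}
B\big(1-(B/\Psi_*)^{p-1}\big)^{-1/(p-1)}.
\end{equation}

We choose a small $\tau$, then a large $K\ge\tau^{-2}$, and then $p_*>p_G$ so close to $p_G$ that $\de\log(2K)$ is small in terms of $\tau$ for all $p<p_*$. Fix such a $p$. For each large $J$, define $\ka$ by
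\begin{equation}\label{tune}
\Psi_*=\la^{1/2}P(2h).
\end{equation}
Thus $P(2h)<\Psi_*<\bar P$, with fixed ratios. Since $\ka(\ka h^{-\gamma})^{p-1}T_J^{-\de}=g_J$, equation \eqref{tune} gives $g_J\sim\de K^\de\sim\de$. Consequently $\ka\to0$ and $P(h)\to\infty$ as $J\to\infty$. For large $J$, Proposition \ref{weak} applies, and $\cG(\infty)\les1$ by \eqref{gain}.

\subsection{The equation along rays}
Write $r=|x|$, $\r\relax$\unskip $\rho=r-t$, $\omega=x/r$ and $a_j=\ka U_j^{-\gamma}$. For $t\ge t_*$ and $1\le j\le J$, consider the region
\begin{equation}\label{cap}
|\rho|\le20U_j,\qquad|\omega-e_1|\le5U_j/Y_j .
\end{equation}
In this cap of directions, the computation in Lemma \ref{geom}(1) gives $0\le\rho-\rho_j\le15U_j$. So the region \eqref{cap} contains $B_j(t)$ and is contained in $B_j^*(t)$, and $r^mA_j\sim a_j$ on it. Since $u_j=0$ for $\rho_j\ge4U_j$, it also follows that $u_j$ vanishes near the outer face $\rho=20U_j$.

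\begin{lem}\label{ray}
Let $\bar\cN=1+\sup_{t'\le t}\cN(t')$. Along any curve in \eqref{cap}, parametrized by $t'\in[t_*,t]$, with $\rho$ constant and $|\dot\omega|\les(U_j/t'^3)^{1/2}$, we have
$$\big[r^mw_j\big]_{t_*}^t=\frac\ka2\int_{t_*}^tr^mF_j\,dt'+O(K^{-1/2}a_j\bar\cN).$$
\end{lem}

\begin{proof}
Let $\psi=r^mu_j$ and $L_\pm=\pa_t\pm\pa_r$. Then $r^mw_j=(L_+\psi+L_-\psi)/2$ and
$$L_+L_-\psi=\ka r^mF_j+\mathcal E,\qquad\mathcal E=r^{-2}\big(\Delta_\omega-m(m-1)\big)\psi .$$
Integrating $\pa_1Z_j^au_j$ from $\rho_j=4U_j$ gives $|Z_j^au_j|\les U_jA_j\bar\cN$ for $|a|\le2$. Near $\omega=e_1$, every rotation is a smooth combination of the components of $O$. Hence
$$|\mathcal E|\les t'^{-2}(Y_j/U_j)^2U_ja_j\bar\cN=T_jt'^{-2}a_j\bar\cN ,$$
whose integral over $t'\ge t_*$ is $O(K^{-1}a_j\bar\cN)$.

Next integrate $L_-L_+\psi$ along an incoming radial ray from the outer face. This ray has length $O(U_j)$, so \eqref{moser} gives $|L_+\psi|\les(\ka+K^{-1})a_j\bar\cN$. Finally, $|\nabla_\omega L_-\psi|\les(Y_j/U_j)a_j\bar\cN$, and
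$$\frac{Y_j}{U_j}\int_{t_*}^t|\dot\omega|\,dt'\les(T_j/t_*)^{1/2}\le K^{-1/2}.$$
The lemma follows by integrating the derivative of $L_-\psi$ along the curve, since $\ka\le K^{-1}$ for large $J$.
\end{proof}

\begin{prop}\label{global}
The beams exist for all time, with $\cN\les1$. The function $\bar u$ solves \eqref{eqk} on the past-closed set
$$D=H'\cap\big(\{t\le t_*\}\cup\{\rho\ge2h\}\big).$$
\end{prop}

\begin{proof}
Suppose that $\bar\cN\le K^{1/4}$ up to time $t$. Apply Lemma \ref{ray}, with $\omega$ constant, to the ray through a point of $B_j(t)$. With Proposition \ref{weak} and the first bound in \eqref{moser}, this gives
$$\cM(t)\les1+\int_{t_*}^t(1+\cM)\,d\cG .$$
As $\cG(\infty)\les1$, Gronwall's lemma gives $\cM\les1$, and then \eqref{gron} gives $\cN\les1$. These constants do not depend on $K$. For large $K$ the bootstrap closes, and the beams are global.

It remains to show that $v\sim R$ at each point $z\in D\cap\Omega_1$ with $t\ge t_*$. The ray from time $t_*$ to $z$, with $\rho$ and $\omega$ constant, lies in $H'$. It misses $\Omega_j$ for $j>j(z)$, and it lies in \eqref{cap} for $j\le j(z)$. By parts (1) and (3) of Lemma \ref{profile},
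$$r^mR(z)\sim1+\sum_{j\le j(z)}a_j\sim1+P(\rho).$$
We sum Lemma \ref{ray} over $j$, and use \eqref{tele}, \eqref{w0}, \eqref{close} and Lemma \ref{profile}(3). The contribution of $F_0$ is $O(\ka/\de)$. So $\Psi=r^mv$ satisfies along the ray
\begin{equation}\label{ode}
\Psi(t)=r^m\vl+P(\rho)+\frac\ka2\int_{t_*}^tr^mN(R,v)\,dt'+O\big(\tau(1+P(\rho))\big).
\end{equation}
Here $r^m\vl\sim1$ and $0\le r^mN(R,v)\le t'^{-1-\de}|\Psi|^p$.

For small $\tau$, it follows that $\Psi\ge c(1+P(\rho))$, and that $\Psi$ is a subsolution of the equation for \eqref{odeb} with $B=C+(1+O(\tau))P(\rho)$. The constants $c$ and $C$ do not depend on $\Lambda$. Since $\rho\ge2h$ and $P(2h)\to\infty$, \eqref{tune} gives $B\le\la^{-1/4}\Psi_*$. By \eqref{odeb}, $\Psi\sim1+P(\rho)$, that is, $v\sim R$.
\end{proof}

\subsection{Nonexistence}
Suppose that $u$ solves \eqref{eqk} in distributions for $t<T$, that $\pa_tu\in L^p_{loc}$, and that $u=\bar u$ on $D$. By uniqueness, any solution with our data has these properties. We show that $T$ cannot be arbitrarily large.

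In $H'$, the difference $u-\bar u$ is supported in $\{t\ge t_*,\ \rho\le2h\}$. Let
$$\mathcal D(t,\xi)=\{y:\ |(t+\xi,y)|\le t+2h\}.$$
By \eqref{ubar}, the function $\int(u-\bar u)\,dy$ solves the one-dimensional wave equation in $\xi>h/2$, with zero data and source $\ka G$, where
$$G(t,\xi)=1_{t\ge t_*}\int_{\mathcal D(t,\xi)}\big(|\pa_tu|^p-N(R,v)\big)\,dy .$$
D'Alembert's formula gives, for almost every $(t,\xi)$ with $t>t_*$,
\begin{equation}\label{dal}
\int_{\mathcal D(t,\xi)}(\pa_tu-v)\,dy=\frac\ka2\int_{t_*}^tG(t',\xi)\,dt'+\frac\ka2\int_0^hG(t-a,\xi+2a)\,da .
\end{equation}
Fix $\xi\in(h,(1+\tau)h)$ such that this holds for almost every $t$, and such that $G(\cdot,\xi)$ is locally integrable.

On $\mathcal D(t,\xi)$ we have $|y|^2=(\rho-\xi)(2t+\rho+\xi)$. With $\hat y=y/|y|$, it follows that
$$dy=(1+o(1))\,2^{m-1}r^m(\rho-\xi)^{m-1}\,d\rho\,d\hat y,\qquad|\mathcal D(t,\xi)|=(1+o(1))\,d_0t^m .$$
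Here $d_0=2^{m-1}|\mathbb S^{n-2}|(2h-\xi)^m/m$, and $o(1)\to0$ as $J\to\infty$, uniformly in $t\ge t_*$.

A curve with $\xi$, $\rho$ and $\hat y$ constant has $|\dot\omega|\les(h/t^3)^{1/2}$, so Lemma \ref{ray} applies to it for every $j\le J$. As in \eqref{ode},
$$r^mv-\frac\ka2\int_{t_*}^tr^mN(R,v)\,dt'=(1+O(\tau))P(\rho),$$
and both terms on the left are $O(P(h))$. Integrating in $\rho$ and $\hat y$ gives
\begin{equation}\label{avg}
\int_{\mathcal D(t,\xi)}v\,dy-\frac\ka2\int_{t_*}^t\int_{\mathcal D(t',\xi)}N(R,v)\,dy\,dt'=(1+O(\tau))\,d_0\bar P .
\end{equation}
In the last term of \eqref{dal} we drop $|\pa_tu|^p$. Since $N(R,v)\les(P(h)t^{-m})^p$, that term is at least
$$-C\ka h\,d_0P(h)^pt_*^{-1-\de}\ge-o(1)\,d_0\bar P .$$

Let $I(t)=d_0^{-1}\int_{\mathcal D(t,\xi)}\pa_tu\,dy$. Adding \eqref{dal} and \eqref{avg}, and using H\"older's inequality, we obtain for almost every $t\in(t_*,T)$
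$$I(t)\ge(1-C\tau)\bar P+(1-\tau)\frac\ka2\int_{t_*}^tt'^{-1-\de}|I(t')|^p\,dt' .$$
By \eqref{tune}, $\bar P=\la^{1/2}\Psi_*$. For small $\tau$, comparison with the corresponding differential equation shows that the right side becomes infinite by a finite time which depends only on the parameters. If $T$ exceeds that time, this contradicts $\pa_tu\in L^p_{loc}$. Together with Section \ref{red}, this proves Theorem \ref{main}. \qed

\end{document}
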